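\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newcommand{\tO}{\widetilde O}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\defi}{\operatorname{def}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\evec}{\mathbf{e}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\title{Matrix Products Compute All-Pairs Maximum Flow\\ in Subquartic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Computing a maximum flow separately for every pair of vertices in a dense directed graph takes $n^{4+o(1)}$ time. No polynomially faster algorithm was known, even for unit capacities. Trabelsi (2026) recently gave a subquartic \emph{nondeterministic} algorithm and asked whether an ordinary subquartic algorithm exists. We show that it does. One exact maximum flow can be computed in subquadratic time if the algorithm may also multiply the bit matrices of the capacities by a sublinear number of vectors, and fast matrix multiplication answers these queries for many pairs at once. For polynomially bounded integer capacities this gives two zero-error randomized algorithms:
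\begin{itemize}
\item \textbf{All-Pairs Max-Flow} in $O(n^{3.924})$ time, or $O(n^{3.945})$ using only matrix multiplication bounds from 2024.
\item \textbf{Single-Source Max-Flow} in $O(n^{2.945})$ time.
\end{itemize}
Both algorithms also return a minimum cut for each pair.
\end{abstract}

\section{Introduction}
In undirected graphs, all maximum-flow values fit in one tree~\cite{GH61}, which can be built in almost-linear time~\cite{ALPS23}. Directed graphs have no such structure. The best general method has been to run an almost-linear-time flow algorithm~\cite{CKL22} once per pair, which costs $n^{4+o(1)}$ when the graph is dense. Algebraic algorithms do better in special cases. For unit capacities, Cheung, Lau, and Leung~\cite{CLL13} take $O(m^\omega)$ time, and Akmal and Jin~\cite{AJ23} find all values up to $k$ in $\tO((kn)^\omega)$ time. Neither bound is subquartic for dense graphs with large connectivities. A reduction from 4-Clique~\cite{AGI19} suggests that any improvement must use fast matrix multiplication.

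Trabelsi showed that guessing helps, first for unit capacities~\cite{Tra25} and then in general~\cite{Tra26}. In the latter work a flow is described by $n$ rounded vertex potentials, and matrix products check the potentials of all pairs in $O(n^{3.614})$ time. Finding those potentials still requires a flow computation for each pair. The last open problem of~\cite{Tra26} asks for an algorithm that does not guess:
\begin{center}
\emph{Can directed All-Pairs Max-Flow be solved in $O(n^{4-\varepsilon})$ time?}
\end{center}

We answer this question affirmatively. Write the capacity matrix as $\sum_j2^jA_j$, where the $A_j$ are $0/1$ matrices. A \emph{query} names an index $j$ and a vertex set $U$, and returns $A_j\one_U$ and $A_j^\top\one_U$. Our central result is that a sublinear number of queries removes the need to read the whole graph.

\begin{theorem}[Max-flow from few queries; see Section~\ref{sec:algorithm}]\label{thm:query}
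Let $G$ be a directed graph with $n$ vertices and polynomially bounded integer capacities. Fix $0<\eta\le1/13$ and put $K=\lfloor n^\eta\rfloor$. After $\tO(n^2)$ preprocessing time, a randomized algorithm handles any terminals $s\ne t$ with $n^{2+o(1)}/K$ time and $\tO(n^{1/2}K^{7/2})$ queries. It outputs a minimum $st$-cut and its capacity, or, with polynomially small probability, reports failure.
\end{theorem}

\subsection{Results}
The queried matrices do not depend on $s$ and $t$, so one matrix product answers one query for every pair. Table~\ref{tab:results} lists the resulting bounds.

\begin{table}[ht]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Problem (dense directed graphs)} & \textbf{Previous bound} & \textbf{Here}\\
\midrule
All pairs & $n^{4+o(1)}$~\cite{CKL22} & $O(n^{3.924})$\\
 & $O(n^{3.614})$, nondeterministic~\cite{Tra26} & \\
\addlinespace
Single source, all sinks & $n^{3+o(1)}$~\cite{CKL22} & $O(n^{2.945})$\\
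\bottomrule
\end{tabular}
\caption{Running times for polynomially bounded integer capacities.}\label{tab:results}
\end{table}

\paragraph{All pairs.}
The first application removes the nondeterminism from the subquartic theorem of~\cite{Tra26}.

\begin{theorem}[Subquartic All-Pairs Max-Flow; see Section~\ref{sec:applications}]\label{thm:main}
In a directed graph with polynomially bounded integer capacities, the maximum-flow values and minimum cuts of all ordered pairs can be computed by a zero-error algorithm that, with high probability, runs in time
\[
n^{4-\eta+o(1)},\qquad \eta=\min\Bigl\{\frac1{13},\ \frac{7-2\,\omega(2,1,1)}9\Bigr\}.
\]
\end{theorem}

The bound $\omega(2,1,1)<3.250385$ of~\cite{WXXZ24}, which is among those used in~\cite{Tra26}, gives $O(n^{3.945})$. Uzna\'nski's bound $\omega(2,1,1)\le25/8$~\cite{Uzn26} gives $O(n^{3.924})$. The theorem covers all-pairs edge connectivity and, by splitting vertices, vertex capacities.

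\paragraph{Single source.}
A batch of only $n$ pairs is already enough for a polynomial saving.

\begin{theorem}[Many pairs; see Section~\ref{sec:applications}]\label{thm:pairs}
In the same setting, any $q\ge n$ pairs can be handled in time $q\,n^{2-\eta+o(1)}$, where $\eta=\min\{1/13,(5-2\omega)/9\}$.
\end{theorem}

With $\omega\le9/4$~\cite{OAI26}, the flows from one source to all sinks take $O(n^{2.945})$ time. The older bound $\omega<2.372$~\cite{WXXZ24} gives $O(n^{2.972})$.

We do not reach the exponent $\omega(2,1,1)$ suggested by 4-Clique, and the verifier of~\cite{Tra26} remains faster than our algorithm when a guess is allowed.

\subsection{Technical overview}
\paragraph{Near and far arcs.}
Suppose first that the graph is acyclic, and cut a topological order into $K$ buckets. The arcs inside buckets number about $n^2/K$, so we can read them. A path uses fewer than $K$ of the remaining \emph{far} arcs. Vertex potentials may therefore violate each far arc by about $1/K$ and still be rounded to a good cut. With this tolerance, the far arcs can be given a smooth cost and represented by a small random sample, which we redraw through queries only $K^{O(1)}$ times.

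\paragraph{Paying for the near arcs once.}
Solving a new flow problem after each redraw would cost at least $K\cdot n^2/K$ and save nothing. Instead, one local search runs through all the samples, and its work is charged to a single potential function. The search is the cut-toggling method of Li~\cite{Li26} and Li and Wice~\cite{LW26}, built on the dynamic min-ratio cuts of~\cite{BCK24}. We attach exponential springs to the vertices so that they stay where the current sample is accurate. If the springs end a round stretched, the potential has dropped. If they end it relaxed, we have found a flow.

\paragraph{Backward arcs.}
For general graphs we use the weak expander hierarchy with star shortcuts of Bernstein, Blikstad, Li, Saranurak, and Tu~\cite{BBLST25}, which builds on~\cite{BBST24}. The bottom-up construction, the splitting of stars, and their small capacity scale are theirs. We need a version that never lists the arcs, so we prove it from scratch, together with a rounding lemma that uses only the vertex potentials.

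\paragraph{Dense flows.}
A maximum flow may use $\Omega(n^2)$ arcs~\cite{Tra26}, so we cannot afford to write it down. Following the spirit of~\cite{Tra26}, we describe most of it by potentials. Clipped potentials would leave many tiny residual capacities. We use linear costs instead, chosen to have few ties, so that almost every arc is full or empty. Lee~\cite{Lee26} uses generic costs for a related certificate. The potentials are computed on a random sample and then transferred to the real arcs, and the remaining error is repaired by sparse flows.

\section{Preliminaries}\label{sec:prelim}
Networks are directed and may have parallel arcs. For a network $H$, let $H(S)$ be the capacity of the arcs leaving $S$, and let $H[C]$ be the subnetwork induced by $C$. A \emph{pseudoflow} $f$ satisfies $0\le f_e\le c_e$, and $\ex_f(v)$ is its net outflow at $v$. We write $x_+=\max\{x,0\}$ and $a(S)=\sum_{v\in S}a_v$. The exponent for multiplying an $n^2\times n$ matrix by an $n\times n$ matrix is $\omega(2,1,1)$. ``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$. We assume that $n$ is large, so that $K$ exceeds every polylogarithmic quantity below.

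As in~\cite{BCK24}, real potentials and probabilities are kept to polylogarithmically many bits. Flows and cut capacities are exact. Rational capacities always have a polynomially bounded common denominator.

\begin{theorem}[Static flows~\cite{CKL22,BCK24,BNW22,ST83,KP15}]\label{thm:static}
In a network with $m$ arcs and polynomially bounded integer data, a maximum or minimum-cost flow, and shortest-path distances in its residual network, can be computed in $m^{1+o(1)}$ time. In $\tO(m)$ further time one can list the endpoints and amounts of a path decomposition, or make the flow acyclic with the arcs that are neither empty nor full forming a forest.
\end{theorem}

We state the next theorem in the form given in~\cite{LW26}.

\begin{theorem}[Min-ratio cuts~{\cite[Theorem~5.4]{BCK24}}]\label{thm:ds}
Consider an undirected graph with weights $\mathbf u_e\in[n^{-O(1)},n^{O(1)}]$, a polynomially bounded vector $\mathbf g\perp\one$, potentials $y$, and a threshold $\kappa$. For some $\alpha=n^{o(1)}$, a deterministic data structure supports edge insertions and deletions, changes to two entries of $\mathbf g$, and reading an entry of $y$. It maintains numbers $\hat g\le0<\hat u$ and an implicit set $Z$ with
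\[
\mathbf g(Z)=\hat g,\qquad \mathbf u(\partial Z)\le\hat u,\qquad
\frac{\hat g}{\hat u}\le\frac1\alpha\min_S\frac{\mathbf g(S)}{\mathbf u(\partial S)}.
\]
A \emph{toggle} adds a chosen step of at most $1/\hat u$ to $y$ on $Z$. It reports every edge $e=\{u,v\}$ for which $\mathbf u_e(y_u-y_v)$ has changed by at least $\kappa$ since $e$ was inserted or last reported. Each operation takes $n^{o(1)}$ amortized time, and $T$ toggles report $n^{o(1)}T/\kappa$ edges.
\end{theorem}

The following is the argument of~\cite{Li26,LW26}, stated for general terms.

\begin{lemma}[Balancing]\label{lem:balance}
Let $\Psi(y)=\langle g,y\rangle+\sum_{e=(u,v)}\phi_e(y_u-y_v)$, where $g\perp\one$, $\phi_e'>0$, and $1/\phi_e'$ is $(1/\mu)$-Lipschitz. Assume that $\mu$ and the derivatives encountered lie in $[n^{-O(1)},n^{O(1)}]$ and that $g$ is polynomially bounded. We can insert and delete terms in $n^{o(1)}$ amortized time. We can also \emph{balance}, that is, move $y$ without ever increasing $\Psi$ until
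\begin{equation}\label{eq:balanced}
-g(S)\le2\sum_{e=(u,v)\text{ leaving }S}\phi_e'(y_u-y_v)\qquad\text{for all }S.
\end{equation}
If this lowers $\Psi$ by $D$, it takes $n^{o(1)}(1+D/\mu)$ amortized time.
\end{lemma}
\begin{proof}
Let $\mathbf u_e$ be the value of $\phi_e'/\mu$ when $e$ was last inserted, and reinsert an edge whenever it is reported. Use $\mathbf g=g/\mu+\sum_e\mathbf u_e(\evec_u-\evec_v)$ and $\kappa=1/(100\alpha)$. While $\hat g/\hat u\le-1/(4\alpha)$, toggle with step $\kappa/\hat u$.

Throughout a toggle, the argument of $\phi_e$ is within $2\kappa/\mathbf u_e$ of its value at insertion. The Lipschitz condition gives $|\phi_e'/\mu-\mathbf u_e|\le3\kappa\mathbf u_e$. Hence $\Psi/\mu$ changes at rate at most $\hat g+3\kappa\hat u\le-\hat u/(5\alpha)$, and each toggle lowers $\Psi$ by at least $\mu\kappa/(5\alpha)$. This pays for the toggles and the reported edges. On termination, $\mathbf g(S)\ge-\mathbf u(\partial S)/4$ for every $S$. Thus $-g(S)/\mu$ is at most $5/4$ times the $\mathbf u$-weight leaving $S$, which implies~\eqref{eq:balanced}.
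\end{proof}

\paragraph{Sampling cuts.}
Let $f\ge0$ be arc weights on at most $N$ vertices. Keep each arc independently with probability $p_e$, and give a kept arc weight $\tilde f_e=f_e/p_e$. Suppose that $f_e\le\theta p_e$ whenever $p_e<1$. The Chernoff bound and a union bound over all sets show that, with probability $1-2e^{-N}$,
\begin{equation}\label{eq:chernoff}
f(S)/2-2\theta N\le\tilde f(S)\le2f(S)+2\theta N\qquad\text{for all }S,
\end{equation}
where $f(S)$ denotes the weight leaving $S$.

\section{The max-flow algorithm}\label{sec:algorithm}
Subsections~\ref{sec:structured}--\ref{sec:stars} find an approximate maximum flow in a succinctly described network. Subsection~\ref{sec:dense} shows that all our residual networks have such a description and proves Theorem~\ref{thm:query}.

\subsection{Structured networks (what the queries reveal)}\label{sec:structured}
\begin{definition}[Structured network]
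A network $R$ on $V$ with polynomially bounded integer capacities is \emph{structured} if it consists of $\tO(n^2/K)$ \emph{explicit} arcs, stored in adjacency lists, and of \emph{implicit} arcs given as follows. For each $j$ and each $A\in\{A_j,A_j^\top\}$, there is a partition of $V$ into at most $K^3$ \emph{cells}, with some ordered pairs of cells marked. Each $(u,v)$ in a marked pair with $A[u,v]=1$ gives an implicit arc of capacity $2^j$, unless that arc is on a list of $\tO(n^{7/4}K^{1/4})$ \emph{exceptions}.
\end{definition}

The implicit arcs between two given vertices can be found in $\tO(1)$ time. For $C\subseteq V$, put
\[
\size(C)=|C|n/K+\#\{\text{explicit arcs with tail in }C\}+K^2\cdot\#\{\text{exceptions with tail in }C\}.
\]
This quantity is additive, and $\size(V)=\tO(n^2/K)$ because $K\le n^{1/13}$.

\begin{lemma}[Counting and sampling]\label{lem:access}
Let the vertices of $C$ carry at most $M$ distinct labels, and let $B\ge1$. With $\tO(K^3M+|C|/B)$ queries, we can find the capacity of the implicit arcs from each $u\in C$ to each label. This takes $\tO(n)$ time per query and $\tO(1)$ time per exception with tail in $C$. Given probabilities $p_e$ that depend only on the capacity of $e$ and the labels of its endpoints, we can also sample each implicit arc of $R[C]$ independently with probability $p_e$, in $\tO(B)$ further time per sampled arc.
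\end{lemma}
\begin{proof}
For each matrix, group $C$ by cell and label, and split the groups into pieces of at most $B$ vertices. Query every piece and subtract the exceptions. This gives the number of implicit arcs from every $u$ to every piece. These arcs share one probability, so the number to be sampled is binomial. Draw that number and, if it is positive, scan the piece and choose that many arcs uniformly.
\end{proof}

\subsection{Rounding (small violations are harmless)}\label{sec:rounding}
Fix a structured network $R$. We use two parameters, $L=O(\log n)$ and $\psi\le1/K$ with $1/\psi=\tO(K)$, which are set in Subsection~\ref{sec:stars}. Put
\[
\epsilon=\frac{\psi}{12LK},\qquad\text{so that }1/\epsilon=\tO(K^2).
\]

\begin{definition}[Star system]
A \emph{star system} consists of a linear order on $V$ and at most $L$ \emph{levels}. Level $i$ has a partition of $V$ into intervals of the order, and weights $w_i:V\to\mathbb Z_{\ge0}$. The \emph{star} of a level-$i$ interval $I$ is a new center vertex, joined to each $u\in I$ in both directions with capacity $\psi w_i(u)$.

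Let $C$ be a union of intervals at every level. The system \emph{covers $C$ up to $w:V\to\mathbb Z_{\ge0}$} if each backward arc of $R[C]$ is either \emph{pending} or \emph{assigned} to a level at which its endpoints share an interval. The arcs out of $u$ assigned to level $i$ must have total capacity at most $w_i(u)$, and the pending arcs out of $u$ must have total capacity at most $w(u)$.
\end{definition}

With the centers placed optimally, the star arcs leaving $S\subseteq V$ have capacity
\[
\sigma(S)=\psi\sum_i\ \sum_{I\text{ at level }i}\min\{w_i(I\cap S),\,w_i(I\setminus S)\}.
\]
Splitting an interval cannot increase $\sigma(S)$. Cut the order into at most $K$ \emph{buckets} of at most $\lceil n/K\rceil$ consecutive vertices, and let $\pi(v)$ be the index of the bucket of $v$. Put $\spn(I)=\max_I\pi-\min_I\pi$. The spans at one level sum to at most $K$.

In this subsection and the next, the system covers $C$ up to $w$, and we are given supplies $a\ge0$ and sink capacities $b\ge0$ on $C$. The \emph{value} of $S\subseteq C$ is
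\[
\val(S)=a(C\setminus S)+b(S)+R[C](S).
\]

\begin{lemma}[Rounding]\label{lem:round}
Given potentials $y$ on $C$ and $z_I$ on the centers of the intervals inside $C$, put
\begin{align*}
\cost={}&\sum_{u\in C}\bigl(a_u(1-y_u)_++b_u(y_u)_+\bigr)
+\sum_{e=(u,v)\in R[C]}c_e\bigl(y_u-y_v-\epsilon|\pi(u)-\pi(v)|\bigr)_+\\
&+\psi\sum_i\ \sum_{I\subseteq C\text{ at level }i}\ \sum_{u\in I}w_i(u)\,|y_u-z_I|.
\end{align*}
In $\tO(|C|K)$ time we can draw a random $S\subseteq C$ with $\mathbb E\val(S)\le4\cost+4\epsilon Kw(C)$.
\end{lemma}
\begin{proof}
Call $u\in I$ \emph{anchored} at $I$ if $|y_u-z_I|\le\epsilon\spn(I)/\psi$. Let $I_u$ be an interval of largest span at which $u$ is anchored, with $\spn(I_u)=0$ if there is none. For \emph{every} ordered pair in $C$, write $\Delta=\pi(u)-\pi(v)$ and define the length
\[
\ell(u,v)=(y_u-y_v-\epsilon|\Delta|)_++2\epsilon\Delta\cdot\one[\Delta>\spn(I_u)].
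\]
We call the second term the \emph{surcharge}.

\paragraph{The lengths are cheap.}
An arc with a surcharge is backward. If it is pending, its surcharge is at most $2\epsilon K$. If it is assigned to a level with interval $I$, then $\spn(I)\ge\Delta>\spn(I_u)$. So $u$ is not anchored at $I$, and the surcharge is at most $2\epsilon\spn(I)\le2\psi|y_u-z_I|$. By the covering property,
\begin{equation}\label{eq:cheap}
\sum_u\bigl(a_u(1-y_u)_++b_u(y_u)_+\bigr)+\sum_{e\in R[C]}c_e\ell(e)\le2\cost+2\epsilon Kw(C).
\end{equation}

\paragraph{The paths are long.}
We claim that $\operatorname{dist}_\ell(u,v)\ge y_u-y_v-1/2$. Put $\hat y=y+\epsilon\pi$, and call a step $(u,v)$ \emph{special} if $0<\Delta\le\spn(I_u)$. Every other step satisfies $\hat y_u-\hat y_v\le\ell(u,v)$. A special step satisfies $\hat y_u-\hat y_v\le\ell(u,v)+2\epsilon\spn(I_u)$.

Walk along any path. On reaching a special step out of $u$, skip to the last special step whose tail $u'$ has $I_{u'}=I_u$, and take that step. Both tails are anchored at $I_u$, so $\hat y_u-\hat y_{u'}\le2\epsilon\spn(I_u)/\psi+\epsilon\spn(I_u)$. The skip and the step together lose at most $5\epsilon\spn(I_u)/\psi$, and no interval is charged twice. The total loss is at most $5\epsilon LK/\psi=5/12$. Passing from $\hat y$ back to $y$ loses at most $\epsilon K\le1/12$, which proves the claim.

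\paragraph{The cut.}
Let $D(v)=\min_u\{(1-y_u)_++\operatorname{dist}_\ell(u,v)\}$. Then $1/2-y_v\le D(v)\le(1-y_v)_+$ and $D(v)\le D(u)+\ell(u,v)$. Choose a uniform threshold in $[0,1/2]$, and let $S$ contain the vertices with $D$ at most the threshold. Then $u\notin S$ with probability at most $2(1-y_u)_+$, and $u\in S$ with probability at most $2(y_u)_+$. An arc $e$ leaves $S$ with probability at most $2\ell(e)$. Now~\eqref{eq:cheap} gives the stated expectation.

To compute $D$, sort each bucket by $y$ and keep the arcs between consecutive vertices, in both directions. From $u$ to each other bucket, keep the arcs to the two vertices whose potentials are nearest to $y_u-\epsilon|\Delta|$ from above and below. These $O(|C|K)$ arcs preserve all distances, so Dijkstra's algorithm applies.
\end{proof}

\subsection{A flow or a cut (few samples suffice)}\label{sec:flowcut}
\begin{lemma}[Flow or cut]\label{lem:flowcut}
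Let $F$ and the nonzero entries of $a,b,w,w_i$ lie in $[n^{-O(1)},n^{O(1)}]$, and let $k=K$. With $n^{o(1)}\size(C)$ time and $\tO(K^9|C|/n)$ queries, we find with high probability one of the following:
\begin{enumerate}
\item[(i)] a set $S\subseteq C$ with $\val(S)\le32F+w(C)/K$;
\item[(ii)] a subnetwork $H'\subseteq R[C]$ with $\tO(\size(C))$ arcs such that
\[
a(C\setminus S)+b(S)+kH'(S)+\sigma(S)\ge F/15\qquad\text{for all }S\subseteq C.
\]
\end{enumerate}
Suppose that $C=V$ and that $F$ is at most $\tO(n^{3/2}K^{1/2})$ times the smallest implicit capacity. Then the same holds with $k=1$, using $\tO(n^{1/2}K^{7/2})$ queries.
\end{lemma}
\begin{proof}
If $|C|\le n/K$, read all of $R[C]$ and apply Theorem~\ref{thm:static}. Assume from now on that $|C|>n/K$.

\paragraph{The potential function.}
Add the stars inside $C$, a source $s^*$ with arcs of capacity $a_u$, and a sink $t^*$ with arcs of capacity $b_u$. Discard arcs of capacity zero. The result has $N=\tO(|C|)$ vertices. Let $Y$ consist of the implicit arcs between different buckets, and let $X$ consist of all other arcs. We list $X$ in $\tO(\size(C))$ time. Let $\Lambda$ be a sufficiently large multiple of $\log n$, and put
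\[
\xi=\frac\epsilon\Lambda,\qquad r=\frac\xi\Lambda,\qquad
\lambda=\frac F{200N},\qquad\theta=\frac{\xi F}{N\Lambda^4},\qquad
\mu=\frac F{\Lambda(|X|+Nn/K)}.
\]
Since $n/K\ge K^{12}$, we have $\mu\le\lambda r$ and $\mu\le\theta\xi/2$. For $e\in X$ and $e\in Y$, respectively, define
\[
\phi_e(x)=\begin{cases}c_ex,&x\ge0,\\-\mu\ln(1+c_e|x|/\mu),&x<0,\end{cases}
\qquad\qquad
\chi_e(x)=c_e\,\xi\ln\bigl(1+e^{(x-\epsilon)/\xi}\bigr).
\]
Both derivatives lie in $(0,c_e]$, and $1/\phi_e'$ is $(1/\mu)$-Lipschitz. Moreover,
\[
\chi_e(x)\ge c_e(x-\epsilon)_+,\qquad\chi_e'\le\chi_e/\xi,\qquad0\le\chi_e''\le\chi_e'/\xi.
\]
Writing $x_e=y_u-y_v$ for $e=(u,v)$, let
\[
\Phi(y)=\sum_{e\in X}\phi_e(x_e)+\sum_{e\in Y}\chi_e(x_e)-F(y_{s^*}-y_{t^*}).
\]
We start at $y=0$, where $\Phi\le F$. If the potentials are polynomially bounded, the choice of $\mu$ makes the negative terms $\phi_e$ sum to at least $-F$. In that case, whenever $y_{s^*}-y_{t^*}\le2$ we have $\Phi\ge-3F$, and if also $\Phi\le F$ then
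\begin{equation}\label{eq:budget}
\sum_{e\in X}c_e(x_e)_++\sum_{e\in Y}\chi_e(x_e)\le4F.
\end{equation}

\paragraph{One round.}
A single instance of Lemma~\ref{lem:balance}, with $g=-F(\evec_{s^*}-\evec_{t^*})$, holds the terms of $X$ throughout. It has one extra vertex $o$, and we measure potentials relative to $y_o$. A round starts at a point $y$ satisfying~\eqref{eq:budget}, and replaces the temporary terms of the previous round by the following ones.

First, round $y$ to multiples of $\xi/40$, let $\bar x_e$ be the resulting differences, and put $f_e=\chi_e'(\bar x_e)$ for $e\in Y$. Within distance $\xi/10$ of $\bar x_e$, the derivative $\chi_e'$ lies in $[0.9f_e,1.11f_e]$. Hence $\sum_Yf_e\le5F/\xi$. Sample each $e\in Y$ with probability $p_e=\min\{1,f_e/\theta\}$. For each sampled arc insert the term $\chi_e/p_e$, continued linearly beyond distance $\xi/10$ from $\bar x_e$. Its derivative is at least $0.9\theta$, so it meets the Lipschitz condition.

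Second, let $h_v$ denote the change in $y_v$ during the round. For every vertex $v$, insert two \emph{springs}: the arc $(v,o)$ with term $\lambda(re^{h_v/r}+h_v)$, and the arc $(o,v)$ with term $\lambda(re^{-h_v/r}-h_v)$. They meet the Lipschitz condition because $\mu\le\lambda r$. Their total is
\[
E=\sum_v2\lambda r\cosh(h_v/r),
\]
which starts at $rF/100$. Their derivatives sum to $E/r+F/100$.

Now balance, and let $D\ge0$ be the resulting decrease of $\Psi$. The part of $\Psi$ other than the springs is $n^{O(1)}$-Lipschitz, and $\Psi$ never increases. So $\|h\|_\infty=O(r\log n)$ throughout the round, which is at most $\xi/40$ by the choice of $\Lambda$. In particular, every $x_e$ stays within $\xi/10$ of $\bar x_e$.

\paragraph{Progress.}
Fix any $h$ with $\|h\|_\infty\le\xi/40$. It changes $\chi_e$ by at most $\xi f_e$. The sample estimates the change in $\sum_Y\chi_e$ without bias, with random summands of size at most $\xi\theta$ and total variance $O(\xi\theta F)$. Apply Bernstein's inequality on a grid of $n^{O(N)}$ vectors $h$, fine enough that the Lipschitz bound handles the other vectors. With high probability, the error for all $h$ simultaneously is
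\[
O\bigl(\sqrt{\xi\theta FN\log n}+\xi\theta N\log n\bigr)\le rF/100.
\]
With $E$ now denoting its value at the end of the round, we obtain
\begin{equation}\label{eq:progress}
\Phi(y)-\Phi(y+h)\ge D+E-rF/50.
\end{equation}
We stop if $E<rF/10$, and otherwise we stop if $y_{s^*}-y_{t^*}\ge1$. Every round with $E\ge rF/10$ lowers $\Phi$ by at least $0.08rF$. Since $\Phi$ stays in $[-3F,F]$, there are at most $50/r+1=\tO(K^2)$ rounds. The potentials therefore stay within $O(\Lambda)$, which justifies the boundedness assumptions by induction. By~\eqref{eq:progress}, the values $D$ sum to $O(F)$.

\paragraph{Outcome (i).}
Suppose that we stop with $E\ge rF/10$ and $y_{s^*}-y_{t^*}\ge1$. Shift the potentials so that $y_{t^*}=0$. By~\eqref{eq:budget}, the cost in Lemma~\ref{lem:round} is at most $4F$. With probability at least $1/2$, the rounded set has value at most $32F+8\epsilon Kw(C)\le32F+w(C)/K$. Draw $O(\log n)$ sets, evaluate them by Lemma~\ref{lem:access}, and return the best.

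\paragraph{Outcome (ii).}
Suppose that we stop with $E<rF/10$, so the derivatives of the springs sum to at most $0.11F$. For $S\subseteq C$, let $x(S)$ be $a(C\setminus S)+b(S)+\sigma(S)$ plus the capacity of the arcs of $R[C]\cap X$ leaving $S$. Apply~\eqref{eq:balanced} to $S\cup\{s^*\}$, with the centers placed optimally. This gives $x(S)+1.11\tilde f(S)\ge0.39F$, where $\tilde f$ is the reweighted sample of the last round. Since $2\theta N\le F/100$, inequality~\eqref{eq:chernoff} yields
\[
x(S)+2.22f(S)\ge0.378F.
\]
Draw a fresh sample $H''\subseteq Y$ with probabilities $p_e'=\min\{1,f_e/\min\{\theta,kc_e\}\}$. Since $f_e\le c_e$, each weight $f_e/p_e'$ is at most $kc_e$. So~\eqref{eq:chernoff} gives $f(S)\le2kH''(S)+F/50$, and hence $x(S)+kH''(S)\ge F/15$. Return $H'=(R[C]\cap X)\cup H''$.

\paragraph{Costs.}
Label each vertex by its bucket and its rounded potential, which gives $\tO(K^3)$ labels. A round samples $\tO(|C|K^4)$ arcs. Lemma~\ref{lem:access} with $B=n/K^7$ uses $\tO(K^6+K^7|C|/n)=\tO(K^7|C|/n)$ queries and $\tO(\size(C)/K^2)$ time per round. All the balancing takes $n^{o(1)}(F/\mu+|C|K^6)=n^{o(1)}\size(C)$ time.

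It remains to draw $H''$. If $k=K$, the arcs with $p_e'\le1/K$ are sampled by probing each vertex pair of each matrix with probability $1/K$ and then thinning. This takes $\tO(|C|^2/K)$ time. Every other arc has $p_e'=p_e$, so these cost no more than one round. If $k=1$, the assumption on $F$ gives
\[
\sum_Yp_e'\le\sum_Y(f_e/\theta+f_e/c_e)=\tO(n^{3/2}K^{5/2}),
\]
and we apply Lemma~\ref{lem:access} with $B=n^{1/2}K^{-7/2}$. The query bound follows because $K^9\le n^{1/2}K^{7/2}$.
\end{proof}

\subsection{Building the stars (halving the pending weight)}\label{sec:stars}
We first implement a directed cut-matching game~\cite{KRV09,Lou10} with Lemma~\ref{lem:flowcut}. Let $\tau=O(\log^2n)$ be its number of rounds, put $\beta=1/(80\tau)$, and let $\Gamma$ be a sufficiently large integer of order $\beta^{-1}\log n$.

\begin{lemma}[One component]\label{lem:game}
Let the system cover $C$ up to $w$, and let $T=w(C)>0$. Using $\tO(1)$ calls to Lemma~\ref{lem:flowcut} and $n^{o(1)}\size(C)$ further time, we find with high probability one of the following:
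\begin{enumerate}
\item[(i)] a set $S\subseteq C$ with $w(S),w(C\setminus S)\ge\beta T/2$ and $R[C](S)\le T/(4\Gamma)$;
\item[(ii)] a set $C'\subseteq C$ with $w(C')\ge3T/4$ and a subnetwork $H_C\subseteq R[C]$ with $\tO(\size(C))$ arcs such that, for all $S\subseteq C$,
\[
\min\{w(C'\cap S),w(C'\setminus S)\}\le\nu\,\bigl(KH_C(S)+\sigma(S)\bigr).
\]
Here $\nu$ is a polylogarithmic integer that does not depend on $\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Routing.} Suppose that $w=w^-+w^+$ on $C$, where each part has total $T/2$. We try to route $w^-/\Gamma$ to $w^+/\Gamma$. Let $a,b$ be the supplies and sink capacities that remain, each of total $\rho$. While $\rho\ge\beta T/\Gamma$, call Lemma~\ref{lem:flowcut} with $F=\rho/128$.

A returned set has value at most $\rho/4+T/K\le\rho/2$. Then $a(S)\ge\rho/2$, $b(C\setminus S)\ge\rho/2$, and $R[C](S)\le\rho/2\le T/(4\Gamma)$, so we stop with outcome~(i). If a subnetwork $H'$ is returned, multiply its capacities by $K$, add the stars, and compute a maximum flow. It routes at least $\rho/1920$. Thus $O(\log(1/\beta))$ flows suffice.

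Route the opposite direction in the same way. Decompose all these flows into paths and multiply the amounts by $\Gamma$. Pair the leftover supplies and sinks of each direction arbitrarily, using \emph{fake} entries of total weight at most $2\beta T$. The result is a sparse matrix $M$ with row and column sums $w$, which pairs $w^-$ with $w^+$ in both directions.

\paragraph{Mixing.}
Work on the support of $w$ in $C$, and start with the identity matrix $P$. In each round draw a standard Gaussian vector $\zeta$, compute $z=P\zeta$, and split $w$ into halves at a weighted median of $z$. Obtain $M$ as above, and replace $P$ by $\frac12(I+\operatorname{diag}(w)^{-1}M)P$. We store $P$ as a product of its sparse factors.

The rows $P_u$ have weighted mean $w/T$. Let $\Pi=\sum_uw(u)\|P_u-w/T\|^2$. By convexity and the parallelogram law, a round lowers $\Pi$ by at least $\frac14\sum M_{uv}\|P_u-P_v\|^2$. Paired vertices lie on opposite sides of the median, so
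\[
\sum M_{uv}(z_u-z_v)^2\ge\min_{m\in\mathbb R}\sum_uw(u)(z_u-m)^2.
\]
The right side has expectation $\Pi$. With high probability, $(z_u-z_v)^2\le O(\log n)\|P_u-P_v\|^2$ for all $u,v$. So a round lowers $\Pi$ by $\Omega(\Pi/\log n)$ in expectation; for this estimate, a round that ends in outcome~(i) can be completed with fake entries. After $\tau$ rounds, with high probability, $\Pi$ is an arbitrarily small inverse polynomial. Since $w$ is integral and polynomially bounded, $P_{uv}\ge0.99\,w(v)/T$ for all $u,v$.

\paragraph{Pruning.}
Run the $\tau$-step random walk defined by the factors of $P$, starting from its stationary distribution $w/T$. A given step uses the entry $(u,v)$ of its matrix $M$ with probability $M_{uv}/(2T)$. So the walk uses a fake entry with probability at most $\tau\beta$. Put $u$ in $C'$ if this probability is at most $1/10$ both conditioned on starting at $u$ and conditioned on ending at $u$. One forward and one backward pass over the factors compute these probabilities. Markov's inequality gives $w(C\setminus C')\le20\tau\beta T=T/4$.

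Fix $S\subseteq C$. If $w(S)\le T/2$, a walk starting in $C'\cap S$ ends outside $S$ and avoids fake entries with probability at least $0.39$. If $w(S)>T/2$, a walk ending in $C'\setminus S$ starts in $S$ and avoids fake entries with probability at least $0.39$. In both cases the real entries leaving $S$, summed over all rounds, weigh at least $\frac12\min\{w(C'\cap S),w(C'\setminus S)\}$.

Let $H_C$ be the union of the subnetworks $H'$. Each of the $O(\tau\log(1/\beta))$ flows sends at most $KH_C(S)+\sigma(S)$ along paths from $S$ to $C\setminus S$. This proves~(ii) with $\nu=O(\Gamma\tau\log(1/\beta))$.
\end{proof}

Let $L=O(\log n)$ exceed by one the binary logarithm, rounded up, of an upper bound on the total capacity of $R$. Set $\psi=1/(2\nu LK)$.

\begin{lemma}[A complete star system]\label{lem:stars}
With $n^{2+o(1)}/K$ time and $\tO(K^9)$ queries, we find with high probability a star system that covers $V$ up to $w=0$, and a subnetwork $H\subseteq R$ with $\tO(n^2/K)$ arcs such that $\sigma(S)\le H(S)$ for all $S\subseteq V$.
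\end{lemma}
\begin{proof}
Start with an arbitrary order, no levels, and empty $H$. Let $w(u)$ be the capacity out of $u$, and declare all backward arcs pending. We add levels until $w=0$. We maintain that every level contributes at most $H(S)/L$ to $\sigma(S)$.

To build level $i$, set $w'=0$ and process $C=V$ recursively as follows. If $w(C)=0$, then $C$ becomes a level-$i$ interval with zero weights. Otherwise apply Lemma~\ref{lem:game}, using the stars of the earlier levels.
\begin{itemize}
\item In outcome (i), move $C\setminus S$ before $S$ while preserving the order inside each side. Split the earlier intervals inside $C$ accordingly. For each $u\in S$, add to $w'(u)$ the capacity from $u$ to $C\setminus S$, computed by Lemma~\ref{lem:access} or, if $|C|\le n/K$, directly. These arcs are pending for the next level, and the arcs in the other direction are forward. All other arcs keep their status, so both sides are covered up to $w$. Recurse on both.
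\item In outcome (ii), make $C$ a level-$i$ interval and add $H_C$ to $H$. For $u\in C'$, set $w_i(u)=w(u)$ and assign the pending arcs of $R[C]$ out of $u$ to level $i$. For $u\in C\setminus C'$, set $w_i(u)=0$ and add $w(u)$ to $w'(u)$.
\end{itemize}
Afterwards the system covers $V$ up to $w'$, which replaces $w$.

Each split reduces the weight of a component by a factor of at least $1-\beta/2$, so there are at most $\Gamma$ layers of splits. The cuts of one layer add at most $w(V)/(4\Gamma)$ to $w'(V)$. All pruned vertices together add at most $w(V)/4$. Thus $w'(V)\le w(V)/2$, and by integrality $L$ levels suffice. Components in one layer are disjoint, which gives the bounds on time, queries, and the size of $H$.

Finally, splitting does not increase the contribution of the earlier levels, so together they contribute at most $H(S)$. Sum inequality~(ii) of Lemma~\ref{lem:game} over the level-$i$ intervals. The new level contributes at most $\psi\nu(K+1)H(S)\le H(S)/L$.
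\end{proof}

\subsection{Dense flows (moving a flow from a sample to the graph)}\label{sec:dense}
Call the arcs of $A_j$, each of capacity $2^j$, \emph{class $j$}. During preprocessing, keep each arc of each class independently with probability $1/K$, and give it capacity $K2^j$. These \emph{samples} have $\tO(n^2/K)$ arcs in total. Put $\delta=\lceil c\,n^{3/2}\sqrt{K\log n}\rceil$ for a sufficiently large constant $c$.

\begin{lemma}[Transfer]\label{lem:transfer}
With high probability, the following hold for every $j$.
\begin{enumerate}
\item[(a)] The capacities leaving any set in class $j$ and in its sample differ by at most $2^j\delta$.
\item[(b)] Given any integral pseudoflow $\tilde f$ on the sample, we can find an integral pseudoflow $f$ on class $j$ with $\|\ex_f-\ex_{\tilde f}\|_1\le2\cdot2^j\delta$. It is described by a partition of $V$ into at most $K^3$ cells. In each ordered pair of cells, all arcs are full, or all are empty, or the amounts are listed explicitly. Only $O(n^2/K)$ amounts are listed. Finding $f$ and $\ex_f$ takes $n^{2+o(1)}/K$ time and $O(K^3)$ queries.
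\end{enumerate}
\end{lemma}
\begin{proof}
Fix a partition of $V$ into $K^2$ \emph{groups} of size at most $\lceil n/K^2\rceil$, and let $\gamma(v)\in\{1,\dots,K^2\}$ be the group of $v$. Give the pair $(u,v)$ the cost $\gamma(u)\gamma(v)$. Consider any $y\in\{0,\dots,nK^4\}^V$. Sort each group by $y$, breaking ties by vertex index, and cut it into at most $K$ cells of size at most $\lceil n/K^3\rceil$. Call a pair of cells \emph{full} if $y_u-y_v>\gamma(u)\gamma(v)$ for all its vertex pairs, \emph{empty} if the opposite strict inequality holds for all of them, and \emph{free} otherwise.

\paragraph{Few vertex pairs are free.}
Call $(u,v)$ a \emph{tie} if $y_u-y_v=\gamma(u)\gamma(v)$. If $(u,v)$ and $(u',v)$ are ties and $\gamma(u)\ne\gamma(u')$, then $\gamma(v)=(y_u-y_{u'})/(\gamma(u)-\gamma(u'))$ is determined by $u$ and $u'$. So there are $O(n^3/K^2)$ such triples $(u,u',v)$. There are also $O(n^3/K^2)$ triples with $\gamma(u)=\gamma(u')$. By Cauchy--Schwarz, there are $O(n^2/K)$ ties.

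Now fix two groups. A free pair of cells that does not consist only of ties is split by one of the conditions $y_u-y_v>\gamma(u)\gamma(v)$ and $y_u-y_v\ge\gamma(u)\gamma(v)$. Each condition is monotone in the sorted orders, so it splits at most one pair of cells on each antidiagonal, and at most $2K$ in all. Altogether, the free pairs of cells contain $O(n^2/K+K^4\cdot K\cdot n^2/K^6)=O(n^2/K)$ vertex pairs.

\paragraph{The sample is accurate.}
For a set $S$, let $\Xi(y,S)$ be the largest net outflow from $S$ of a pseudoflow that saturates the full pairs and avoids the empty pairs. It is a sum of arc capacities with coefficients in $\{-1,0,1\}$ that depend only on $y$ and $S$. There are $n^{O(n)}$ choices of $(y,S)$. By Bernstein's inequality and a union bound, with high probability $\Xi(y,S)$ differs between class $j$ and its sample by at most $2^j\delta$ for all choices. The same argument proves~(a).

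\paragraph{The transfer.}
On the sample, compute a minimum-cost flow with excess $\ex_{\tilde f}$. Add a root with zero-cost arcs to all vertices of its residual network, and let $y$ be the negated distances from the root. Then $y\in\{0,\dots,nK^4\}^V$. By complementary slackness, the flow saturates the full pairs and avoids the empty ones. Hence $\ex_{\tilde f}(S)\le\Xi(y,S)$ on the sample, and $\ex_{\tilde f}(S)\le\Xi(y,S)+2^j\delta$ on class $j$, for every $S$.

In class $j$, saturate the full pairs, and compute the resulting excesses with one query per cell. Read the arcs in the free pairs. The part of $\ex_{\tilde f}$ that remains to be routed exceeds the free capacity leaving any set by at most $2^j\delta$. So a maximum flow on the free arcs leaves at most $2^j\delta$ units of supply unrouted, which proves~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
Let $W$ bound the capacities, and let $d=nW(\evec_s-\evec_t)$. Define the \emph{deficiency} of a pseudoflow as $\defi(f)=\frac12\|d-\ex_f\|_1$. By max-flow/min-cut, the least deficiency in a network $G'$ is
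\begin{equation}\label{eq:duality}
\max_S\bigl(d(S)-G'(S)\bigr).
\end{equation}
The \emph{gap} of $f$ is its deficiency minus this optimum. The gap equals the maximum flow in the residual network from the supplies $a=(d-\ex_f)_+$ to the sinks $b=(\ex_f-d)_+$.

Let $G_j$ consist of the classes of index at least $j$ and the samples of the lower classes. Thus $G_0=G$, and $G_J$ consists only of samples for some $J=O(\log n)$. Compute an integral pseudoflow of gap zero in $G_J$ by Theorem~\ref{thm:static}. For $j=J-1,\dots,0$, we turn a gap-zero pseudoflow of $G_{j+1}$ into one of $G_j$.

\paragraph{One stage.}
Apply Lemma~\ref{lem:transfer}(b) to the flow on the sample of class $j$. This raises the deficiency by at most $2^j\delta$. By part~(a), the optimum~\eqref{eq:duality} drops by at most $2^j\delta$. So the gap is at most $\Delta=2\cdot2^j\delta$.

Let $R$ be the residual network. Call an arc in a full or empty pair \emph{touched} once an augmentation has changed its flow. The explicit arcs of $R$ come from the samples, the free pairs, and the touched arcs. An untouched arc of class $j'$ in an empty pair gives an implicit arc of $A_{j'}$, and one in a full pair gives an implicit arc of $A_{j'}^\top$. The touched arcs are the exceptions, and we bound their number below. Thus $R$ is structured, and all its implicit capacities are at least $2^j$.

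While $\Delta\ge1$, apply Lemma~\ref{lem:stars} to the current $R$, and then Lemma~\ref{lem:flowcut} with $C=V$, $k=1$, and $F=\Delta/64$. In outcome~(i), the gap is at most $\Delta/2$, and we halve $\Delta$. In outcome~(ii), since $\sigma(S)\le H(S)$, the explicitly known network $H\cup H'$ supports a flow of value at least $F/30$. Augment by an integral maximum flow of $H\cup H'$, and subtract $F/30$ from $\Delta$. After $O(\log n)$ iterations $\Delta<1$, and the gap is zero by integrality.

\paragraph{Few arcs are touched.}
By Theorem~\ref{thm:static}, we may take each augmenting flow to be acyclic, with fewer than $n$ arcs that are neither empty nor full. We count the saturated implicit arcs by a standard argument (see~\cite{KL15}). In a topological order of the flow, $\tO(n\sqrt\delta)$ arcs advance by at most $\sqrt\delta$ positions. At most $2\cdot2^j\delta$ units cross each prefix of the order, so $O(n\sqrt\delta)$ saturated implicit arcs advance further. Over all $O(\log^2n)$ augmentations, we touch $\tO(n\sqrt\delta)=\tO(n^{7/4}K^{1/4})$ arcs, as required. The time and query bounds now follow from Lemmas~\ref{lem:flowcut}, \ref{lem:stars}, and~\ref{lem:transfer}.

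\paragraph{Checking the answer.}
After the last stage, apply Lemmas~\ref{lem:stars} and~\ref{lem:flowcut} once more with $F=1/64$. When the gap is zero, outcome~(ii) is impossible, so we obtain a set $S$ of value at most $1/2$, and hence of value zero. Check this value exactly, and report failure if the check fails or if a time, query, or size limit was exceeded.

Whatever the random choices were, $f$ is a pseudoflow of $G$ whose excesses we know exactly. If $\val(S)=0$, then $S$ contains all remaining supply and no remaining sink, and no residual arc leaves it. So $d(S)-G(S)=\defi(f)$, and $S$ attains the maximum in~\eqref{eq:duality}. That maximum is $nW$ minus the maximum $st$-flow value, which is positive. Hence $S$ is a minimum $st$-cut, of capacity $nW-\defi(f)$.
\end{proof}

\section{Applications}\label{sec:applications}
\paragraph{Shared batching.}
Preprocess once, and run the algorithm of Theorem~\ref{thm:query} for $q$ pairs side by side. Advance each copy to its next query. Then answer all waiting queries by multiplying each $A_j$ and $A_j^\top$ by one $n\times q$ matrix of zeros and ones. The outputs have $O(\log n)$ bits, and the exponents of matrix multiplication are the same over all fields of characteristic zero, so the products can be computed exactly within the usual bounds. If $\operatorname{MM}(q)$ is the time for one product, the total time is
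\begin{equation}\label{eq:batch}
q\,n^{2+o(1)}/K+\tO(n^{1/2}K^{7/2})\cdot\operatorname{MM}(q).
\end{equation}
A pair that reports failure is solved directly by Theorem~\ref{thm:static}. With high probability no pair fails, and the output is always correct.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $q=n(n-1)$ we have $\operatorname{MM}(q)=n^{\omega(2,1,1)+o(1)}$. The second term of~\eqref{eq:batch} is at most $n^{4-\eta+o(1)}$ when $\frac12+\frac72\eta+\omega(2,1,1)\le4-\eta$, that is, when $\eta\le(7-2\omega(2,1,1))/9$. The bound $\omega(2,1,1)<3.250385$ allows $\eta=0.0554$. The bound $\omega(2,1,1)\le25/8$ allows $\eta=1/13$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
For $q\ge n$, splitting into square products gives $\operatorname{MM}(q)=q\,n^{\omega-1+o(1)}$. The second term of~\eqref{eq:batch} is at most $q\,n^{2-\eta+o(1)}$ when $\eta\le(5-2\omega)/9$. For $\omega\le9/4$ we may take $\eta=1/18$.
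\end{proof}

\section{Open problems}
\begin{enumerate}
\item \textbf{The right exponent.} Can All-Pairs Max-Flow be solved in $n^{\omega(2,1,1)+o(1)}$ time, or at least as fast as it can be verified in~\cite{Tra26}? Our limit $\eta\le1/13$ comes from subtracting $\tO(n^{7/4}K^{1/4})$ exceptions in each of $\tO(K^2)$ rounds.
\item \textbf{Determinism.} Is there a deterministic subquartic algorithm?
\item \textbf{Sparser graphs.} Our bound improves on $mn^{2+o(1)}$ only for very dense graphs. Is $O(mn^{2-\varepsilon})$ possible whenever $m\ge n^{1+\Omega(1)}$?
\end{enumerate}

\end{document}
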